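\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bt}{\mathbf t}
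\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\wt}{wt}

\title{\Large\textbf{Graph products of finite-dimensional algebras\\ and the free group factor}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a graph product of matrix algebras, or of algebras of finite groups, over a cycle of length at least five is a free group factor. If the vertex algebras have dimensions $d_i$, the graph product is isomorphic to $L(\bF_2)$ when $1-\sum 1/d_i+\sum 1/(d_id_{i+1})<0$, and it is strongly $1$-bounded otherwise. For the standard lattices in Bourdon's hyperbolic buildings, the group factor is therefore a free group factor exactly when the Menger curve at infinity has conformal dimension less than $2$. We also give a sufficient condition for general graphs, which every connected graph meets after subdivision. The proof deforms the relation that closes up the cycle into a free Haar unitary, and shows that the isomorphism class is constant along the deformation.
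\end{abstract}

\section*{Introduction}

Graph products were introduced for groups by Green \cite{Gr90}, and for operator algebras by M\l otkowski \cite{Ml04} and by Caspers and Fima \cite{CF17}. Charlesworth, de Santiago, Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite{CdS24} decided when a graph product is diffuse, amenable, a factor, or full, assuming that the vertex algebras contain suitable centered unitaries. For instance, a join-irreducible graph with at least three vertices then always gives a full factor. The next question is which factor it is.

For diffuse vertex algebras there are strong rigidity theorems: over a cycle of length at least five, the factor remembers the cycle \cite{HI25}. Much less is known for finite-dimensional vertex algebras. The atoms of the graph product were computed in \cite{CJ25}. The authors of \cite{CdS24} showed in \cite{CdS23}, under an arithmetic hypothesis on the traces, that vanishing of the first $L^2$-Betti number forces strong $1$-boundedness, which rules out a free group factor. In the opposite direction, Dykema's work \cite{Dy93,Dy11} identifies the algebra when the graph is obtained by gluing cliques along cliques. The minimal graphs not of this form are the cycles of length at least four. Horbez and Ioana \cite{HI25} point to cycles of length at least five as an open case, even for two-dimensional vertex algebras.

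Two recent results bear on this problem. Shlyakhtenko \cite{Sh26a} proved that surface groups give free group factors, using their splittings over cyclic subgroups. OpenAI \cite{OAI26} proved that all free group factors are isomorphic; see also \cite{Sh26b}. One is left to ask which algebras are isomorphic to the single factor $L(\bF_2)\cong L(\bF_\infty)$.

We say that a tracial algebra is of \emph{group type} if it is a twisted group algebra of a nontrivial finite group, with its canonical trace. Examples are $\bC^d$ with equal weights and $M_n(\bC)$, for $d,n\geq2$, and $L(H)$ for a nontrivial finite group $H$.

\begin{introthm}\label{thm:A}
Let $M$ be the graph product of algebras $M_1,\dots,M_p$ of group type over a cycle of length $p\geq5$. Put $d_i=\dim M_i$ and, with indices modulo $p$,
\[
\chi=1-\sum_{i=1}^p\frac1{d_i}+\sum_{i=1}^p\frac1{d_id_{i+1}}.
\]
\begin{enumerate}[(1)]
\item If $\chi<0$, then $M\cong L(\bF_2)$.
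\item If $\chi\geq0$, then $M$ is strongly $1$-bounded. In particular, it is not a free product of two diffuse algebras.
\end{enumerate}
\end{introthm}

\noindent Part (2) follows quickly from known results, and the new content is part (1). For example, a pentagon of copies of $\bC^3$ and a hexagon of copies of $M_2(\bC)$ give $L(\bF_2)$, while a pentagon of copies of $M_2(\bC)$ does not. Copies of $\bC^2$ give $L(\bF_2)$ for every $p\geq5$.

The graph product of $p$ groups of order $q\geq3$ over a cycle is a uniform lattice in Bourdon's building $I_{p,q}$. It is hyperbolic, and its boundary is a Menger curve of conformal dimension $1+\log(q-1)/\operatorname{arccosh}(\frac{p-2}2)$ \cite{Bo97}.

\begin{introcor}\label{cor:B}
Let $\Gamma$ be a graph product of groups of order $q\geq3$ over a cycle of length $p\geq5$. The following are equivalent:
\begin{enumerate}[(i)]
\item $L(\Gamma)\cong L(\bF_2)$;
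\item $L(\Gamma)$ is not strongly $1$-bounded;
\item $\beta_1^{(2)}(\Gamma)>0$;
\item $\partial\Gamma$ has conformal dimension less than $2$;
\item $p\geq q+2$.
\end{enumerate}
\end{introcor}

\noindent No finite index subgroup of these groups splits over a virtually cyclic subgroup \cite{Bow98}, so the method of \cite{Sh26a} does not reach them. Whether $L(\Gamma)$ detects the vanishing of $\beta_1^{(2)}(\Gamma)$ is listed as open in \cite{Sh26b}. The corollary shows that it does within this family.

Now let $\cG=(\cV,\mathcal E)$ be any graph, with vertices labelled by integers $d_v\geq2$. For $I\subseteq\cV$ put
\[
\kappa(I)=\sum_{Q\subseteq I\text{ a clique}}(-1)^{|Q|}\prod_{v\in Q}\frac1{d_v},
\]
where the empty clique is included. For a cycle of length at least five, $\kappa(\cV)=\chi$. Let $\cC$ be the smallest class of labelled graphs that contains the complete graphs and is closed under the following two operations:
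\begin{enumerate}[(a)]
\item gluing two graphs along a common clique;
\item joining two distinct vertices of the same component by a path with new interior vertices, provided that the vertex set $I$ of this path satisfies $\kappa(I)<0$.
\end{enumerate}

\begin{introthm}\label{thm:C}
Let $\cG\in\cC$ be join-irreducible with at least three vertices. Every graph product over $\cG$ of algebras of group type with dimensions $d_v$ is isomorphic to $L(\bF_2)$.
\end{introthm}

\noindent If all labels equal $d$, an induced path has $\kappa<0$ exactly when it has at least $d+2$ vertices. So the theorem applies to any connected graph with at least one edge, once every edge is replaced by such a path. We do not classify graph products over arbitrary graphs, and we do not treat vertex algebras with arbitrary traces.

Both theorems rest on one isomorphism. Given finite groups $\Gamma_1,\dots,\Gamma_p$, let
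\begin{equation}\label{eq:F}
F=\big\langle\,\Gamma_1,\dots,\Gamma_p,z\ \big|\ [\Gamma_i,\Gamma_{i+1}]=1\ (1\leq i<p),\ [z^{-1}\Gamma_pz,\Gamma_1]=1\,\big\rangle .
\end{equation}
This group is virtually free, and adding the relation $z=1$ gives the graph product $\Gamma$ over the cycle.

\begin{introthm}\label{thm:D}
If $p\geq5$ and $\chi<0$ for the orders $d_i=|\Gamma_i|\geq2$, then $L(F)\cong L(\Gamma)*L(\bZ)$.
\end{introthm}

\noindent We construct algebras $P_t$, for $0\leq t\leq1$, in which $z=e^{itS}$ with $S$ uniformly distributed on $[-\pi,\pi]$. The endpoints are the two sides of Theorem~\ref{thm:D}. Geometrically, every chamber of the building of $\Gamma$ carries a curvature $tS$. To increase the curvature of one chamber without disturbing the others, we push the change to infinity along a branching wall. An average over walls is square summable when $\chi<0$, and this gives a vector field. Its coefficients are not summable, and the intermediate traces are not group traces, so the existing methods for integrating such fields do not apply. We integrate it by a Lipschitz estimate in $L^2$, which comes from a ping-pong argument.

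Several ideas come from elsewhere. Flows driven by group cocycles and a free variable are used in \cite{Sh09,OAI26,Sh26b}, and isomorphisms by transport go back to \cite{GS14}. The traces on $P_t$ are modelled on the planar master field and its braid invariance \cite{Le17,CDG17}, and they rely on bases of Cohen--Lyndon type \cite{CL63}. Walls running to infinity are analogous to the one-ended dual forests of \cite{CGMT}, and the threshold $\chi=0$ is the one in the $L^2$-cohomology of buildings \cite{DDJO}. The duality argument in Section~\ref{sec:transport} is in the spirit of \cite{DL89}. Appendix~\ref{app}, which removes the extra free factor in Theorem~\ref{thm:D}, adapts the argument of \cite{OAI26,Sh26b} to the cocycles that occur here.

\tableofcontents

\section{Preliminaries}

\subsection{Words and graph products}

Graphs are finite and simple. Let $\Gamma$ be the graph product of finite groups $\Gamma_v$ of orders $d_v\geq2$. A word in the vertices is \emph{reduced} if any two occurrences of a vertex are separated by a different vertex not adjacent to it. Every $g\in\Gamma$ has a \emph{reduced expression} $a_1\cdots a_n$, with $a_j\in\Gamma_{s_j}\setminus\{e\}$ and $s_1\cdots s_n$ reduced. It is unique up to swapping consecutive letters whose vertices are adjacent \cite{Gr90}. We call $s_1\cdots s_n$ the \emph{type} of $g$ and put $|g|=n$.

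A vertex $v$ is a \emph{left} (\emph{right}) \emph{descent} of $g$ if some reduced expression of $g$ begins (ends) in $\Gamma_v$. If $|gh|=|g|+|h|$, we say that $gh$ is \emph{reduced} and that $g$ is a \emph{prefix} of $gh$. We use the same terms for reduced words. The normal form gives the following facts.
\begin{enumerate}[(W1)]
\item The descents of $g$ on a given side form a clique.
\item The product $gh$ is reduced if and only if no right descent of $g$ is a left descent of $h$. Its left descents are then those of $g$, together with those of $h$ that are adjacent to all vertices in the type of $g$.
\item Two prefixes of one element that have the same length, and the same unique right descent, are equal.
\end{enumerate}
For (W3), order the letters of a reduced expression by the transitive closure of ``occurs earlier, at an equal or non-adjacent vertex''. Prefixes correspond to lower sets. A prefix with unique right descent $u$ is the lower set generated by one letter from $\Gamma_u$, and these letters are totally ordered.

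Let $M_v=L_{\Omega_v}(\Gamma_v)$ for normalized $2$-cocycles $\Omega_v$, and let $\Omega$ be the pullback of $\prod_v\Omega_v$ under $\Gamma\to\prod_v\Gamma_v$. The copies of $M_v$ in $L_\Omega(\Gamma)$ are $\cG$-independent and generate. Hence their graph product is $M=L_\Omega(\Gamma)$. We write $\lambda_g$ for the canonical unitaries, and $\Gamma_U$, $M_U$ for the subobjects given by a set $U$ of vertices. Further pullbacks of $\Omega$ are also denoted $\Omega$.

\subsection{Stably free algebras}

Call a tracial algebra $N$ \emph{stably free} if $N*L(\bF_\infty)\cong L(\bF_\infty)$. Separable amenable tracial algebras are stably free \cite{Dy93}.

\begin{lem}\label{lem:stable}
Let $G$ be the fundamental group of a finite graph of groups with finite edge groups, and let $\Omega$ be a $2$-cocycle on $G$. If the twisted algebras of the vertex groups are stably free, then so is $L_\Omega(G)$.
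\end{lem}

\begin{proof}
Write $L=L(\bF_\infty)$, and let $D$ be a finite-dimensional subalgebra of a stably free algebra $N$. Trace-preserving unital embeddings of $D$ into a $\mathrm{II}_1$ factor are unitarily conjugate. So there is an isomorphism $N*L\cong D*L$ fixing $D$. For an amalgam of two such algebras we get
\[
(N_1*_DN_2)*L\cong(N_1*L)*_D(N_2*L)\cong D*L*L\cong L.
\]
For an HNN extension of $N$ over $D$, the two copies of $D$ are unitarily conjugate in $N*L$. The free product of the extension with $L$ is therefore
\[
(N*L)*_D(D\otimes L(\bZ))\cong(D\otimes L(\bZ))*L\cong L.
\]
Now use induction on the number of edges.
\end{proof}

\subsection{Conjugating the elements of a free basis}

\begin{lem}\label{lem:bases}
Let $K$ be a free group with basis $(x_i)_{i\in I}$. Let $A=\ast_{i\in I}A_i$ be a tracial free product, and let $\rho\colon K\to\cU(A)$ be a homomorphism with $\rho(x_i)\in A_i$. If $(k_ix_ik_i^{-1})_{i\in I}$ is another basis of $K$, then the algebras $\rho(k_i)A_i\rho(k_i)^*$ are free and generate $A$.
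\end{lem}

\begin{proof}
The new algebras generate an algebra containing $\rho(K)$, hence every $A_i$.

Suppose first that $I$ is finite. The new basis is reached by finitely many moves, each conjugating one basis element by another one or its inverse \cite{Hu85,Mc86}. Each move conjugates one algebra by a unitary in another, which preserves freeness. The conjugator $k_i$ is determined by the new basis up to right multiplication by a power of $x_i$, and this does not affect the algebra.

In general, fix a finite set $J\subseteq I$. Choose a finite $I'\supseteq J$ such that $K'=\langle x_i:i\in I'\rangle$ contains $k_j$ for all $j\in J$. Apply the Kurosh theorem to $K'\leq\ast_i\langle k_ix_ik_i^{-1}\rangle$, with the identity representing the trivial double cosets. Since $K'$ is a free factor for the first basis, the nontrivial Kurosh factors are $K'$-conjugates of the groups $\langle x_i\rangle$, one for each $i\in I'$. They include $\langle k_jx_jk_j^{-1}\rangle$ for $j\in J$. Comparing ranks shows that the free part is trivial. The finite case, applied to $K'$, gives freeness of the algebras indexed by $J$.
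\end{proof}

\section{Transport along a path of traces}\label{sec:transport}

This section contains the analytic part of the argument. We show that a path of traces gives isomorphic algebras when its velocity solves a linear recursion that contracts in $L^2$.

Let $\bF$ be the free group on a finite set $\Sigma$, and let $a=(a_\sigma)_{\sigma\in\Sigma}$ be a tuple in a tracial von Neumann algebra. For a reduced word $f\in\bF$, define $f(a)$ by substituting $a_\sigma$ for $\sigma$ and $a_\sigma^*$ for $\sigma^{-1}$. For $B\in\bR[\bF]$ put
\[
B\cdot_ay=\sum_fB(f)\,f(a)\,y\,f(a)^*.
\]
We drop the subscript when the tuple is clear. A \emph{trace polynomial} is a linear combination of products of $*$-monomials and traces of $*$-monomials.

\begin{prop}\label{prop:transport}
Fix $B,T\in\bR[\bF]$ and $b_\sigma,c_\sigma\in\bR[\bF]$ for $\sigma\in\Sigma$. For $t\in[0,1]$, let $(P_t,\tau)$ be generated by a tuple $a^t$ of unitaries and a self-adjoint element $S$. Let $A_t$ be the von Neumann subalgebra generated by $\{f(a^t)Sf(a^t)^*:f\in\bF\}$. Suppose that there are $R>0$ and $m\geq1$ such that the following hold for all $t$.
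\begin{enumerate}[(a)]
\item We have $\|S\|\leq R$, and there is a self-adjoint $Y_t\in A_t$ with $\|Y_t\|\leq R$, $\tau(Y_t)=0$ and $Y_t=B\cdot S+T\cdot Y_t$.
\item We have $\|T^m\cdot y\|_2\leq\frac12\|y\|_2$ for all $y\in A_t$ with $\tau(y)=0$.
\item For every $*$-monomial $x$, the function $t\mapsto\tau(x(a^t,S))$ is $C^1$ with derivative $\tau(\delta_tx)$. Here $\delta_t$ is the $*$-derivation given by
\[
\delta_tS=0,\qquad\delta_ta_\sigma=i\,(b_\sigma\cdot S+c_\sigma\cdot Y_t)\,a_\sigma^t.
\]
\end{enumerate}
Then there are trace-preserving isomorphisms $\theta_t\colon P_t\to P_0$ with $\theta_t(S)=S$ and $\theta_t(a_\sigma^t)\in A_0a_\sigma^0$. If $b_\sigma=c_\sigma=0$, then $\theta_t(a^t_\sigma)=a^0_\sigma$. For every $*$-polynomial $x$,
\[
\theta_t(x(a^t,S))=x(a^0,S)+t\,\delta_0x+o(t)\quad\text{in }\|\cdot\|_2\text{ as }t\to0.
\]
\end{prop}

\begin{proof}
Put $B'=(1+T+\dots+T^{m-1})B$, so that $Y_t=B'\cdot S+T^m\cdot Y_t$.

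\medskip\noindent\textbf{Step 1: polynomial vector fields.}
Consider any tracial algebra, any self-adjoint $S$ in it with $\|S\|\leq R$, and any tuple $a$ with $\|a_\sigma\|\leq2$. There is a constant $R'>R$ such that
\[
\|B'\cdot_aS+T^m\cdot_a(y-\tau(y))\|\leq R'\quad\text{whenever }\|y\|\leq R+1.
\]
Let $\psi(x)=\max(-R,\min(x,R))$. Choose real polynomials $\psi_n$ with $|\psi_n'|\leq1$ and $|\psi_n-\psi|\leq1/n$ on $[-R',R']$. For self-adjoint $y$ with $\|y\|\leq R+1$, define
\[
\Psi_{n,a}(y)=\psi_n\big(B'\cdot_aS+T^m\cdot_a(y-\tau(y))\big),
\]
and define $\Psi_a$ in the same way with $\psi$. Let $Y^{(n)}(a)$ be the $n$th iterate of $\Psi_{n,a}$ at $0$, and put
\[
V_n(a)_\sigma=i\,\big(b_\sigma\cdot_aS+c_\sigma\cdot_aY^{(n)}(a)\big)\,a_\sigma.
\]
These are trace polynomials, bounded in operator norm by a constant $C_0$ independent of $n$.

The equation $\dot a=V_n(a)$ therefore has a flow $\Phi_n^h(a)$, defined for $\|a_\sigma\|\leq3/2$ and $|h|\leq1/(2C_0)$. Its Picard iterates are trace polynomials with coefficients polynomial in $h$. For fixed $n$, they converge in operator norm to $\Phi_n^h(a)$, together with their first derivatives in $a$ and $h$. The convergence is uniform in $h$, $a$, $S$ and the ambient algebra, because the derivatives of $V_n$ are bounded in terms of its coefficients.

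\medskip\noindent\textbf{Step 2: estimates in $L^2$, uniform in $n$.}
For $s\in[0,1]$ and $r\leq1/2$, let $\cU_s(r)$ be the set of tuples with $a_\sigma\in A_sa_\sigma^s$ and $\|a_\sigma-a_\sigma^s\|\leq r$. The unitaries $a^s_\sigma$ normalize $A_s$. So for $a\in\cU_s(r)$ the map $y\mapsto T^m\cdot_ay$ preserves $A_s$. As an operator on $L^2(A_s)$ it differs from $y\mapsto T^m\cdot_{a^s}y$ by at most $Cr$, where $C$ depends only on $T^m$. Fix $r$ with $Cr\leq1/4$.

A $1$-Lipschitz real function is $1$-Lipschitz for $\|\cdot\|_2$ on self-adjoint operators. By (b), the maps $\Psi_{n,a}$ and $\Psi_a$ are thus $\frac34$-contractions, for $\|\cdot\|_2$, of the self-adjoint ball of radius $R+1$ in $A_s$. They are also uniformly $\|\cdot\|_2$-Lipschitz in $a\in\cU_s(r)$. Hence $\Psi_a$ has a unique fixed point $Y(a)$, the maps $Y^{(n)}$ are uniformly Lipschitz, and $Y^{(n)}\to Y$ uniformly.

Define $V$ like $V_n$, using $Y$. On $\cU_s(r)$, the fields $V_n$ and $V$ take values in $\prod_\sigma A_sa^s_\sigma$ and have a $\|\cdot\|_2$-Lipschitz constant independent of $n$ and $s$. Moreover $\|V_n-V\|_2\leq\varepsilon_n$, where $\varepsilon_n\to0$ independently of $s$. By (a) we have $Y(a^s)=Y_s$, so $V(a^s)_\sigma=\delta_sa_\sigma$.

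Put $h_0=r/(4C_0)$. For $|h|\leq h_0$, trajectories that start in $\cU_s(r/2)$ stay in $\cU_s(r)$. By Gr\"onwall's inequality the maps $\Phi_n^h$ are uniformly $\|\cdot\|_2$-Lipschitz on $\cU_s(r/2)$, and they converge in $\|\cdot\|_2$ to the flow $\Phi^h$ of $V$. Also $\Phi^h(a^s)\in\cU_s(r/4)$ and $\Phi^{-h}(\Phi^h(a^s))=a^s$.

\medskip\noindent\textbf{Step 3: the flow transports the trace.}
Fix $t_0,t_1\in[0,1]$ with $|t_1-t_0|\leq h_0$, and fix a $*$-monomial $x$. Put $g_n(h,a)=\tau(x(\Phi_n^h(a),S))$, and write $D$ for the real derivative in $a$. The flow property gives $\partial_hg_n=Dg_n[V_n]$.

For a scalar trace polynomial $g$, hypothesis (c) says that $\frac d{ds}g(a^s)=Dg(a^s)[V(a^s)]$. Apply this with the Picard iterates in place of $\Phi_n^{t_1-s}$, integrate in $s$, and pass to the limit using Step 1. We obtain
\[
\tau(x(a^{t_1},S))-g_n(t_1-t_0,a^{t_0})=\int_{t_0}^{t_1}Dg_n(t_1-s,a^s)\big[V(a^s)-V_n(a^s)\big]\,ds.
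\]
The direction of differentiation lies in $\prod_\sigma A_sa_\sigma^s$. By Step 2, the integrand is bounded by $C_x\varepsilon_n$. Letting $n\to\infty$, we see that $(\Phi^{t_1-t_0}(a^{t_0}),S)$ has the same $*$-distribution as $(a^{t_1},S)$. So there is a trace-preserving embedding $\theta\colon P_{t_1}\to P_{t_0}$ with $\theta(S)=S$ and $\theta(a^{t_1})=\Phi^{t_1-t_0}(a^{t_0})$.

\medskip\noindent\textbf{Step 4: surjectivity.}
The maps $\Phi_n^h$ are limits of trace polynomials, so they commute with $\theta$. Thus
\[
\theta\big(\Phi_n^{t_0-t_1}(a^{t_1})\big)=\Phi_n^{t_0-t_1}\big(\Phi^{t_1-t_0}(a^{t_0})\big)\longrightarrow a^{t_0}
\]
in $\|\cdot\|_2$, and $\theta$ is onto. Note that $\theta(A_{t_1})\subseteq A_{t_0}$. Composing finitely many such isomorphisms gives $\theta_t$, with a single step when $t\leq h_0$. The remaining assertions follow from the equation $\frac d{dh}\Phi^h=V(\Phi^h)$.
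\end{proof}

\section{Interpolating between $\Gamma$ and $F$}\label{sec:chambers}

In this section and the next, $\cG$ is the cycle with vertices $1,\dots,p$, where $p\geq5$, and $F$ is the group \eqref{eq:F}. Write $f\mapsto\bar f$ for the quotient map $F\to\Gamma$, and $K$ for its kernel. Put $H_i=\Gamma_i\times\Gamma_{i+1}\leq\Gamma$, with indices modulo $p$.

\subsection{Chambers}

The group $F$ is the fundamental group of a cycle of groups with vertex groups $H_i$ and edge groups $\Gamma_i$. Its Bass--Serre tree $\cT$ contains a line with vertices $o_j$ and edges $e_j=[o_{j-1},o_j]$, for $j\in\bZ$. Here $zo_j=o_{j+p}$, and $e_i$ has stabilizer $\Gamma_i$ for $1\leq i\leq p$.

The group $K$ acts freely on $\cT$. The quotient graph $X=K\backslash\cT$ has the cosets $gH_i$ as vertices and the cosets $g\Gamma_i$ as edges. For $g\in\Gamma$, the \emph{chamber} $C_g$ is the $p$-cycle with edges $g\Gamma_1,\dots,g\Gamma_p$. Let $o$ be the image of $o_0$.

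We view $f\in F$ as a path in $X$ from $o$ to $\bar fo$, by projecting a path from $o_0$ to $fo_0$. The lifts of $g\in\Gamma$ then correspond bijectively to the homotopy classes of paths from $o$ to $go$. In particular $K=\pi_1(X,o)$. The loop $fzf^{-1}$ follows $f$, goes once around $C_{\bar f}$, and returns.

A word $a_1\cdots a_n$ with letters in $\Gamma_1,\dots,\Gamma_p$ defines an element of $F$. Its path can be taken to run successively through the chambers indexed by the partial products. If the word is a reduced expression for $g$, we call this element a \emph{reduced lift} of $g$. A family of lifts $(k_g)_{g\in\Gamma}$ is \emph{admissible} if $(k_gzk_g^{-1})_{g\in\Gamma}$ is a basis of $K$.

Enumerate $\Gamma$ by nondecreasing length, and let $X_{<g}$ be the union of the chambers preceding $C_g$. For $V\subseteq\Gamma$, put $X_V=\bigcup_{g\in V}C_g$.

\begin{lem}\label{lem:shelling}
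\begin{enumerate}[(i)]
\item Suppose that each path $k_g$ runs first in $X_{<g}$ and then in $C_g$. Then $(k_g)$ is admissible. In particular, any choice of reduced lifts is admissible.
\item If $V$ is closed under prefixes and the $k_g$ are reduced lifts, then $(k_gzk_g^{-1})_{g\in V}$ is a basis of $\pi_1(X_V,o)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g\neq e$. The edge $g\Gamma_i$ lies in an earlier chamber exactly when $i$ is a right descent of $g$. The vertex $gH_i$ does so exactly when $i$ or $i+1$ is a right descent. By (W1), $C_g\cap X_{<g}$ is a path with one or two edges. Attaching $C_g$ therefore adds one free generator to the fundamental group. For this generator we may take any loop that travels in $X_{<g}$ to $C_g$, goes around $C_g$, and returns. This proves (i). The same induction inside $V$ proves (ii).
\end{proof}

\subsection{The algebras $P_t$}

Fix $\bt=(t_g)\in\bR^\Gamma$ and an admissible family $(k_g)$. Let $A$ be generated by free self-adjoint elements $S_{k_g}$, $g\in\Gamma$, each uniformly distributed on $[-\pi,\pi]$. Define $\rho\colon K\to\cU(A)$ by $\rho(k_gzk_g^{-1})=\exp(it_gS_{k_g})$. For $k\in K$ put $S_{kk_g}=\rho(k)S_{k_g}\rho(k)^*$. Then, for all $f\in F$ and $k\in K$,
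\begin{equation}\label{eq:model}
S_{kf}=\rho(k)S_f\rho(k)^*,\qquad\rho(fzf^{-1})=\exp(it_{\bar f}S_f).
\end{equation}
By Lemma~\ref{lem:bases}, the elements $S_{k_g'}$ are free and generate $A$ for \emph{every} admissible family $(k_g')$. Together with \eqref{eq:model}, this shows that the joint distribution $\tau_\bt$ of the $\rho(k)$ and the $S_f$ does not depend on the admissible family.

Suppose now that $t_g=t$ for all $g$. If $(k_g)$ is admissible and $f\in F$, then $(fk_{\bar f^{-1}g})_g$ is admissible. So there is a trace-preserving action $\alpha$ of $F$ on $A$ with
\[
\alpha_f(S_{f'})=S_{ff'},\qquad\alpha_f(\rho(k))=\rho(fkf^{-1}),\qquad\alpha_k=\Ad\rho(k)\quad(k\in K).
\]
Let $P_t$ be the corresponding cocycle crossed product of $A_t=A$ by $\Gamma$. It is generated by $S=S_e$ and a unitary representation $\rho_t$ of $F$ that extends $\rho$ and implements $\alpha$. The trace vanishes on $A_t\rho_t(f)$ for $f\notin K$.

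At $t=0$ the representation $\rho$ is trivial and $\Gamma$ acts by a free Bernoulli shift. At $t=1$ the elements $\rho(k_gzk_g^{-1})$ are free Haar unitaries that generate $A$. Thus
\begin{equation}\label{eq:ends}
P_0=L(\Gamma)*W^*(S),\qquad P_1=L(F).
\end{equation}

For $V\subseteq\Gamma$ closed under prefixes, let $A(V)=W^*(S_{k_g}:g\in V)$, where the $k_g$ are reduced lifts. By Lemma~\ref{lem:shelling}(ii) and \eqref{eq:model}, this algebra contains $S_f$ whenever $\bar f\in V$ and the path $f$ can be taken inside $X_V$. In particular, $A(V)$ does not depend on the reduced lifts.

\section{Walls}\label{sec:walls}

We now verify the hypotheses of Proposition~\ref{prop:transport} for the algebras $P_t$. For use in Theorem~\ref{thm:C}, we work with an arc
\[
I=\{1,\dots,\ell\},\qquad\ell\leq p,\qquad\kappa(I)<0.
\]
For Theorem~\ref{thm:A} one takes $\ell=p$. A clique has $\kappa>0$, and a path with three vertices has $\kappa=(1-d_2^{-1})(1-d_1^{-1}-d_3^{-1})\geq0$. Hence $\ell\geq4$, and the complement of the graph induced on $I$ is connected.

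\subsection{The vector field}

Give a reduced word the weight $\wt(s_1\cdots s_n)=\prod_j(d_{s_j}-1)^{-1}$. Words that differ by swaps are called equivalent. Fix distinct non-adjacent vertices $u,v\in I$.

\begin{lem}\label{lem:blocks}
There is a set $\cB$ of pairwise inequivalent reduced words in $I$, all of the same length $n$, such that $\sum_{b\in\cB}\wt(b)>1$ and each $b\in\cB$ has unique left descent $u$ and unique right descent $v$.
\end{lem}

\begin{proof}
Let $w_n$ be the total weight of the equivalence classes of reduced words in $I$ of length $n$. The formula for the growth series of a right-angled Coxeter group \cite[Chapter~17]{Da08} gives, for small $r$,
\[
\Big(\sum_nw_nr^n\Big)\Big(\sum_{Q\subseteq I\text{ a clique}}\ \prod_{i\in Q}\frac{-r}{d_i-1+r}\Big)=1.
\]
If $(w_n)$ were bounded, this would hold on $[0,1)$. The second factor would then be nonnegative at $r=1$, where it equals $\kappa(I)$. So $(w_n)$ is unbounded.

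For each $s\in I$, fix a walk in the complement graph that starts at $s$, visits all of $I$, and ends at $v$. Given a reduced word, choose $s\in I$ that is not a right descent and append the corresponding walk. By (W2), the result is reduced with unique right descent $v$. Extend in the same way on the left, using walks that end at $u$. This creates no new right descent, since the word already contains every vertex of $I$.

The extension changes the length by a bounded amount and the weight by a bounded factor. It is boundedly many-to-one on equivalence classes. Hence the extended words of some length have total weight greater than $1$.
\end{proof}

Put $E_i=\sum_{a\in\Gamma_i\setminus\{e\}}a\in\bZ[F]$. For a reduced word $s_1\cdots s_k$ put
\[
N_{s_1\cdots s_k}=(-1)^kE_{s_k}\cdots E_{s_1},
\]
with $N_\varnothing=1$. Let $(\pi_b)_{b\in\cB}$ be the probability distribution proportional to $\wt(b)$, and define
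\[
T=\sum_{b\in\cB}\pi_bN_b\in\bR[F].
\]
The support of $T$ consists of reduced lifts of distinct elements of $\Gamma$. Each of these has length $n$, unique left descent $v$, and unique right descent $u$. Since $N_b$ has $1/\wt(b)$ terms,
\[
\mu^2:=\sum_\gamma T(\gamma)^2=\sum_b\frac{\pi_b^2}{\wt(b)}=\Big(\sum_b\wt(b)\Big)^{-1}<1.
\]

By (W2), all products of elements of $\supp T$ are reduced lifts. By (W3), different products have different images in $\Gamma$. So the formal sum $y=\sum_{k\geq0}T^k$ satisfies $\sum_\gamma y(\gamma)^2=\sum_k\mu^{2k}<\infty$, and its support is part of an admissible family. The elements $S_\gamma$, $\gamma\in\supp y$, are therefore free. Voiculescu's inequality \cite[Lemma~3.2]{Vo86} for free centered self-adjoint elements states that
\[
\Big\|\sum_jx_j\Big\|\leq\max_j\|x_j\|+2\Big(\sum_j\|x_j\|_2^2\Big)^{1/2}.
\]
It shows that the following series converges unconditionally in norm:
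\begin{equation}\label{eq:Y}
Y_t=\sum_\gamma y(\gamma)S_\gamma,\qquad\|Y_t\|\leq3\pi\|y\|_2,\qquad Y_t=S+T\cdot Y_t.
\end{equation}
This is hypothesis (a) of Proposition~\ref{prop:transport}, with $B=1$.

For a finite or infinite reduced word $\omega=s_1s_2\cdots$ in $I$ and $1\leq i\leq p$, put
\[
\eta_i^\omega=\sum_{k:\,s_k=i}\big(N_{s_1\cdots s_{k-1}}-N_{s_1\cdots s_k}\big)=\sum_{k:\,s_k=i}(1+E_i)N_{s_1\cdots s_{k-1}}.
\]
This function on $F$ is left $\Gamma_i$-invariant, and it has finite support on each fiber of $F\to\Gamma$. By telescoping, $\sum_i\eta_i^\omega$ equals $1-N_\omega$ if $\omega$ is finite, and $1$ if $\omega$ is infinite. Put $\eta_i=\sum_b\pi_b\eta_i^b$, so that $\sum_i\eta_i=1-T$.

Assign the value $h\eta_i$ to the oriented edge $he_i$ of $\cT$, for $h\in F$ and $1\leq i\leq p$. This is an $F$-equivariant $1$-cochain. Let $c(f)\in\bR[F]$ be its sum along the path from $o_0$ to $fo_0$. Then $c(ff')=c(f)+fc(f')$. Define the cocycle $c^\omega$ in the same way from the $\eta_i^\omega$.

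Let $\omega=b_1b_2\cdots$ be a concatenation of independent blocks with law $(\pi_b)$. This word is reduced by (W2), and $\eta_i^\omega=\eta_i^{b_1}+\eta_i^{b_2}N_{b_1}+\eta_i^{b_3}N_{b_2}N_{b_1}+\cdots$. Hence
\begin{equation}\label{eq:average}
c^\omega(z)=1,\qquad\bE\,c^\omega(f)=c(f)\,y.
\end{equation}

\subsection{The derivative of the trace}

The next lemma says that a single wall changes the curvature of a single chamber.

\begin{lem}\label{lem:wall}
Let $\omega$ be an infinite reduced word in $I$, and let $g_0\in\Gamma$. There is an admissible family $(k_g)$ such that every $c^\omega(k_g)$ vanishes on the fiber over $g_0$.
\end{lem}

\begin{proof}
The value $h\eta_i^\omega$ on the edge $he_i$ vanishes on the fiber over $g_0$ unless the image of this edge belongs to the \emph{wall}
\[
\cW=\big\{g_0a_1\cdots a_{k-1}\Gamma_{s_k}:k\geq1,\ a_j\in\Gamma_{s_j}\setminus\{e\}\big\}.
\]
So it suffices to find an admissible family of paths that avoid the open edges in $\cW$.

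Assume first that $g_0=e$. A chamber $C_g$ contains an edge of $\cW$ only if $g$ has type $s_1\cdots s_k$ for some $k\geq0$. In that case it contains exactly the following edges of $\cW$: the edge $g\Gamma_{s_{k+1}}$ and, if $k\geq1$, the edge $g\Gamma_{s_k}$. The latter lies in $X_{<g}$. Therefore $C_e\setminus\cW$ is connected, and for $g\neq e$ every component of $C_g\setminus\cW$ meets $X_{<g}$. By induction, each $X_{<g}\setminus\cW$ is connected. We can thus choose paths as in Lemma~\ref{lem:shelling}(i) that avoid $\cW$.

For general $g_0$, the set $X\setminus\cW$ is connected by translation. Choose a lift $f$ of $g_0$ whose path avoids $\cW$. If $(k_g)$ is the family found above for $e$, then $(fk_{g_0^{-1}g})_g$ has the required property.
\end{proof}

\begin{prop}\label{prop:derivative}
Let $\delta_t\colon\bC[F]*\bC[S]\to P_t$ be the derivation with $\delta_tS=0$ and $\delta_tf=i\,(c(f)\cdot Y_t)\rho_t(f)$. For every $x$, the trace of $x$ in $P_t$ is a smooth function of $t$ with derivative $\tau(\delta_tx)$.
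\end{prop}

\begin{proof}
The derivation is well defined because $c$ is a cocycle. Let $x$ be a monomial. If the product of its letters from $F$ is not in $K$, then the trace of $x$ and $\tau(\delta_tx)$ both vanish identically. Otherwise $x$ belongs to the algebra $\cK$ generated by $K$ and the symbols $S_f=fSf^{-1}$, subject to $kS_fk^{-1}=S_{kf}$. On $\cK$ we have
\begin{equation}\label{eq:deltaK}
\delta_tk=iY_k\rho(k),\qquad\delta_tS_f=i[Y_f,S_f],\qquad\text{where }Y_f=c(f)\cdot Y_t.
\end{equation}

For $g\in\Gamma$ put $Y_f^{g,\omega}=\sum_{\bar h=g}c^\omega(f)(h)S_h$, a finite sum. Let $\delta^{g,\omega}$ be given by \eqref{eq:deltaK} with $Y_f^{g,\omega}$ in place of $Y_f$. It is a derivation on $\cK$, because $c^\omega$ is a cocycle and left multiplication by $K$ preserves each fiber. By \eqref{eq:average} and the unconditional convergence in \eqref{eq:Y}, we have $Y_f=\sum_g\bE\,Y_f^{g,\omega}$ in norm. Hence
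\[
\tau(\delta_tx)=\sum_{g\in\Gamma}\bE\,\tau(\delta^{g,\omega}x).
\]

Fix $g$ and $\omega$. Take the family $(k_h)$ from Lemma~\ref{lem:wall} with $g_0=g$, and put $x_h=k_hzk_h^{-1}$. The elements $x_h^{\pm1}$ and $S_{k_h}$ generate $\cK$. We have $c^\omega(x_h)=k_h+(1-x_h)c^\omega(k_h)$. Restricting to the fiber over $g$ gives
\[
\delta^{g,\omega}S_{k_h}=0,\qquad\delta^{g,\omega}x_h=\begin{cases}iS_{k_g}\rho(x_g),&h=g,\\0,&h\neq g.\end{cases}
\]
In the model for $\tau_\bt$ built from this family, $\delta^{g,\omega}$ is therefore differentiation with respect to $t_g$. Since $\tau_\bt$ does not depend on the family, $\tau(\delta^{g,\omega}x)=\partial_{t_g}\tau_\bt(x)$ for every $\omega$. Finally, $\tau_\bt(x)$ is a smooth function of finitely many of the $t_g$. Summing over $g$ completes the proof.
\end{proof}

\subsection{The spectral estimate}

\begin{prop}\label{prop:spectral}
Let $T$ act on $L^2(A_t)\ominus\bC1$ through $\alpha$, or on $\ell^2(\Gamma)$ by left translation. In both cases
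\[
\|T^m\|\leq\mu^m+m\mu^{m-1}\sum_\gamma|T(\gamma)|\qquad(m\geq1).
\]
\end{prop}

\begin{proof}
Let $U$ be the set of $g\in\Gamma$ for which $v$ is not a left descent. It is closed under prefixes, and $U^c$ is the disjoint union of the sets $aU$ for $a\in\Gamma_v\setminus\{e\}$. Below, $\gamma$ ranges over $\supp T$. We omit the bar when $\gamma$ multiplies elements of $\Gamma$.

If $g\in U^c$, then $u$ is not a left descent of $g$ by (W1). So $\gamma g$ is reduced and lies in $U^c$. If $g\in U$, then $\gamma^{-1}g$ is reduced by (W2). Its left descents are equal or adjacent to $u$, so it lies in $U$. Using (W3), we conclude:
\begin{equation}\label{eq:pingpong}
\text{the sets $\gamma U^c$ are disjoint subsets of $U^c$, and the sets $\gamma^{-1}U$ are disjoint subsets of $U$.}
\end{equation}
By (W2), each of $\gamma U^c$ and $\gamma^{-1}U$ is closed under reduced multiplication on the right. Their complements $\gamma U$ and $\gamma^{-1}U^c$ are therefore closed under prefixes.

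Call a family of reduced lifts \emph{adapted} if, for $g\in U^c$, the word defining $k_g$ begins in $\Gamma_v$. Put
\[
A_-=A(U),\qquad A_+=\bigvee_{a\in\Gamma_v\setminus\{e\}}\alpha_a(A_-).
\]
For every adapted family, $A_-=W^*(S_{k_g}:g\in U)$ and $A_+=W^*(S_{k_g}:g\in U^c)$. So $A_t=A_+*A_-$. Let $\cH_\pm$ be the closed span of the alternating centered words that begin in $A_\pm$. Then $L^2(A_t)\ominus\bC1=\cH_+\oplus\cH_-$. Fix an adapted family $(k_g)$.

\medskip\noindent\textbf{Claim 1:} the spaces $\alpha_\gamma(\cH_+)$ are mutually orthogonal subspaces of $\cH_+$.

By \eqref{eq:pingpong}, the reduced lifts $\gamma k_g$, for all $\gamma$ and all $g\in U^c$, are part of one adapted family $(k'_g)$. Then $\alpha_\gamma(A_+)=W^*(S_{k'_g}:g\in\gamma U^c)$. For $g\in U$, the partial products of the word $\gamma k_g$ are prefixes of $\gamma$ or elements of $\gamma U$. The prefixes of $\gamma$ are too short to lie in $\gamma U^c$, so they also lie in $\gamma U$. Hence
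\[
\alpha_\gamma(A_-)\subseteq A(\gamma U)=W^*(S_{k'_g}:g\in\gamma U).
\]
It follows that $\alpha_\gamma(\cH_+)$ lies in the closed span of the centered reduced words in the free algebras $W^*(S_{k'_g})$ whose first letter has index in $\gamma U^c$. These spans are mutually orthogonal and contained in $\cH_+$.

\medskip\noindent\textbf{Claim 2:} the spaces $\alpha_\gamma^{-1}(\cH_-)$ are mutually orthogonal subspaces of $\cH_-$.

Choose an adapted family $(k'_g)$ containing all $\gamma^{-1}k_g$ with $g\in U$. Then $\alpha_\gamma^{-1}(A_-)=W^*(S_{k'_g}:g\in\gamma^{-1}U)$. For $g\in U^c$, write the words for $\gamma$ and $k_g$ as $a_0\gamma'$ and $ak$, with $a_0,a\in\Gamma_v$. The partial products of the word $\gamma'^{-1}(a_0^{-1}a)k$ are proper prefixes of $\gamma^{-1}$ or elements of $\gamma^{-1}U^c$. Proper prefixes of $\gamma^{-1}$ are too short to lie in $\gamma^{-1}U$. Thus $\alpha_\gamma^{-1}(A_+)\subseteq A(\gamma^{-1}U^c)$, and we conclude as in Claim 1.

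\medskip
By the two claims, $T$ preserves $\cH_+$ and has norm $\mu$ there, while $T^*$ preserves $\cH_-$ and has norm $\mu$ there. So $T$ is block triangular with diagonal blocks of norm $\mu$. Its off-diagonal block has norm at most $\sum_\gamma|T(\gamma)|$, and the estimate follows. On $\ell^2(\Gamma)$, use \eqref{eq:pingpong} directly with $\cH_+=\ell^2(U^c)$ and $\cH_-=\ell^2(U)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

We prove a relative and twisted version. Let $F_0\leq F$ be generated by the stabilizers of the vertices $o_j$ with $\ell-p\leq j\leq0$. It maps isomorphically onto $\Gamma_J$, where $J=\{\ell,\ell+1,\dots,p,1\}$ is the arc complementary to the interior of $I$.

\begin{thm}\label{thm:relative}
Suppose that $\kappa(I)<0$, and let $\Omega$ be a normalized $2$-cocycle on $\Gamma$. There is a trace-preserving isomorphism $L_\Omega(F)\to L_\Omega(\Gamma)*L(\bZ)$ that sends $\lambda_f$ to $\lambda_{\bar f}$ for all $f\in F_0$.
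\end{thm}

\begin{proof}
Since $\eta_i=0$ for $i\notin I$, the cocycle $c$ vanishes on the stabilizers that generate $F_0$. Choose a finite generating set $\Sigma$ of $F$ containing these stabilizers. Apply Proposition~\ref{prop:transport} with $a^t_\sigma=\rho_t(\sigma)$, $B=1$, $b_\sigma=0$ and $c_\sigma=c(\sigma)$. Here we lift $T$ and the $c(\sigma)$ to $\bR[\bF]$, lifting $0$ to $0$. Hypothesis (a) is \eqref{eq:Y}, hypothesis (b) follows from Proposition~\ref{prop:spectral}, and hypothesis (c) is Proposition~\ref{prop:derivative}.

We obtain an isomorphism $\theta\colon P_1\to P_0$ with $\theta(\rho_1(f))\in A_0\rho_0(f)$ for all $f$, and $\theta(\rho_1(f))=\rho_0(f)$ for $f\in F_0$. By \eqref{eq:ends}, this settles the untwisted case.

The map $\theta$ sends each summand of $L^2(P_1)=\bigoplus_gL^2(A_1)\rho_1(k_g)$ into the corresponding summand of $L^2(P_0)$. Since $\theta$ is onto, $\theta(A_1)=A_0$. For $t=0,1$, consider the subalgebra of $P_t\mathbin{\bar\otimes}L_\Omega(\Gamma)$ generated by $A_t\otimes1$ and the unitaries $\rho_t(f)\otimes\lambda_{\bar f}$. It is $L_\Omega(F)$ for $t=1$ and $L_\Omega(\Gamma)*W^*(S)$ for $t=0$. The map $\theta\otimes\mathrm{id}$ carries the first onto the second.
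\end{proof}

\section{Identifying the graph product}\label{sec:proofs}

Theorem~\ref{thm:relative} will show that our graph products are stably free. To remove the stabilization we need a cocycle. Call a cocycle $D\colon\Gamma\to\ell^2_\bR(\Gamma)$, for the left regular representation, \emph{rational} if there are $B,T\in\bR[\Gamma]$ such that $T$ has spectral radius less than $1$ on $\ell^2(\Gamma)$ and
\[
D_g\in\bR[\Gamma]+\bR[\Gamma](1-T)^{-1}B\qquad\text{for all }g\in\Gamma.
\]

\begin{lem}\label{lem:cocycle}
In the setting of Section~\ref{sec:walls}, $\Gamma$ has an unbounded rational cocycle that vanishes on $\Gamma_J$.
\end{lem}

\begin{proof}
Let $\cH=\bigoplus_{i\in I}\ell^2(\Gamma)^{\Gamma_i}$, where the superscript denotes left invariant vectors. Let $\cH_0$ be the subspace on which $\sum_i\xi_i=0$. As a right $L(\Gamma)$-module it has dimension at least $\sum_{i\in I}1/d_i-1$.

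Given $\xi\in\cH_0$, put $\xi_i=0$ for $i\notin I$. Summing the cochain $he_i\mapsto\bar h\xi_i$ from $o_0$ to $fo_0$ gives a cocycle on $F$. It vanishes on $z$ and on $F_0$. So it descends to a cocycle $D$ on $\Gamma$ that vanishes on $\Gamma_J$.

Suppose that $D$ is bounded, so that $D_g=\zeta-g\zeta$ for some $\zeta$. Subtracting $\zeta$ from the primitive of the cochain gives an equivariant function on the vertices of $\cT$. Thus $\xi_i=\zeta_i-\zeta_{i-1}$ with $\zeta_j\in\ell^2(\Gamma)^{H_j}$, where $j$ is taken modulo $p$. If $\ell<p$, then $\zeta_\ell=\dots=\zeta_p$ is invariant under the infinite group generated by $\Gamma_\ell$ and $\Gamma_1$, so it is zero. In either case $\xi$ lies in a fixed closed submodule $\cH_1$ of dimension at most $\sum1/(d_id_j)$, the sum being over the edges $\{i,j\}$ in $I$. Since $\kappa(I)<0$, we have $\dim\cH_1<\dim\cH_0$.

By Proposition~\ref{prop:spectral}, the image of $T$ in $\bR[\Gamma]$ has spectral radius less than $1$. As $\sum_i\eta_i=1-T$, the map
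\[
\xi\longmapsto\Big(\xi_i-\eta_i(1-T)^{-1}\sum_j\xi_j\Big)_{i\in I}
\]
is a bounded projection of $\cH$ onto $\cH_0$. Hence some real, finitely supported $\xi$ is mapped outside $\cH_1$. The cocycle of its image is unbounded and rational.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

We first show by induction that $M$ is stably free for every $\cG\in\cC$. For a complete graph, $M$ is finite-dimensional. Operation (a) is an amalgamation over a finite subgroup, so Lemma~\ref{lem:stable} applies.

Suppose that $\cG$ is obtained by operation (b) from a graph with vertex set $\cV_0$. Let $I$ be the vertex set of the new path. Let $J$ be the vertex set of a shortest path in $\cV_0$ between its endpoints. Then $C=I\cup J$ is an induced cycle. Its length is at least five, because $\kappa\geq0$ for triangles, squares, and paths with three vertices. We have $M=M_{\cV_0}*_{M_J}M_C$. Theorem~\ref{thm:relative}, applied to $C$, gives
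\[
M*L(\bZ)=M_{\cV_0}*_{M_J}\big(M_C*L(\bZ)\big)\cong L_\Omega\big(\Gamma_{\cV_0}*_{F_0}F\big).
\]
The group on the right is the fundamental group of a cycle of groups with finite edge groups. Its vertex groups are $\Gamma_{\cV_0}$ and the finite groups $H_1,\dots,H_{\ell-1}$. By Lemma~\ref{lem:stable}, $M*L(\bZ)$ is stably free, and hence so is $M$.

Now assume that $\cG$ is join-irreducible with at least three vertices. By \cite[Theorem~2.4]{CdS24}, $L(\Gamma)$ is a diffuse full factor, so $\Gamma$ is ICC and nonamenable. It is acylindrically hyperbolic by \cite[Corollary~2.13]{MO15}. It has no nontrivial finite normal subgroup, so it contains a malnormal free subgroup of rank two \cite[Theorem~6.14 and Proposition~4.33]{DGO}. In particular, it contains a malnormal infinite cyclic subgroup.

Consider the last nontrivial operation in the construction of $\cG$. If it is (a), then $\Gamma$ splits nontrivially over a finite subgroup. The action on the Bass--Serre tree gives an unbounded cocycle with finitely supported values, which is rational. If it is (b), take the cocycle on $\Gamma_C$ from Lemma~\ref{lem:cocycle} and extend it by zero on $\Gamma_{\cV_0}$. The extension is again unbounded and rational.

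Proposition~\ref{prop:absorb} now gives $M\cong M*L(\bF_\infty)\cong L(\bF_\infty)$. The last factor is isomorphic to $L(\bF_2)$ by \cite{OAI26}.\qed

\subsection{Proofs of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}

A cycle of length at least five is join-irreducible. If $\chi<0$, it is obtained from an edge by operation (b). So part (1) is a case of Theorem~\ref{thm:C}.

For part (2), fill each chamber of $X$ with a $2$-cell. By the proof of Lemma~\ref{lem:shelling}, the resulting complex is contractible. The group $\Gamma$ acts on it properly and cocompactly, so
\begin{equation}\label{eq:euler}
\beta_2^{(2)}(\Gamma)-\beta_1^{(2)}(\Gamma)=\chi.
\end{equation}
An $\ell^2$ $2$-cycle is a vector in $\ell^2(\Gamma)$ whose sum over every coset $g\Gamma_i$ vanishes. Hence $\beta_2^{(2)}(\Gamma)=\tau(\bigwedge_i(1-q_i))$, where $q_i=d_i^{-1}\sum_{a\in\Gamma_i}a$ is a projection of trace $1/d_i$. The first theorem of \cite{CJ25} says that such an intersection of graph-independent projections is either zero or has trace $\sum_Q(-1)^{|Q|}\prod_{i\in Q}\tau(q_i)$, summed over the cliques. This sum is $\chi$. If $\chi\geq0$, both alternatives give $\beta_1^{(2)}(\Gamma)=0$ by \eqref{eq:euler}.

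Let $\Gamma'$ be the kernel of $\Gamma\to\prod_i\Gamma_i$. It is infinite, finitely presented and residually finite \cite{Gr90}, and $\beta_1^{(2)}(\Gamma')=0$. For finitely presented sofic groups this vanishing implies that $L(\Gamma')$ is strongly $1$-bounded \cite{Sh21,HJK24}. Since $\Omega$ is trivial on $\Gamma'$, this algebra is a diffuse regular subalgebra of $M$. So $M$ is strongly $1$-bounded \cite{Ha18}. Finally, $M$ is Connes embeddable \cite{Ca16}, and a free product of two diffuse Connes embeddable algebras is not strongly $1$-bounded \cite{Ju07}. This proves Theorem~\ref{thm:A}.

In Corollary~\ref{cor:B} we have $\chi=1-p/q+p/q^2$. So $\chi<0$ means $p>q+1+\frac1{q-1}$, which is (v) because $q\geq3$. By Bourdon's formula, (iv) means $(q-1)+\frac1{q-1}<p-2$, which is the same inequality. Condition (iii) is equivalent to $\chi<0$ by \eqref{eq:euler} and the argument above. Conditions (i) and (ii) are equivalent to it by Theorem~\ref{thm:A}.\qed

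\appendix

\section{Removing the stabilization}\label{app}

The strategy in this appendix is that of \cite{OAI26,Sh26b}: a cocycle that is small on the generators and large on a long word exchanges that word with a free variable. Our cocycles may span a module of very small dimension. We therefore make the exchange on one small projection at a time.

\begin{prop}\label{prop:absorb}
Let $\Gamma$ be a finitely generated nonamenable group with a malnormal infinite cyclic subgroup $\Lambda$ and an unbounded rational cocycle $D$. Then $M=L_\Omega(\Gamma)$ satisfies $M\cong M*L(\bF_\infty)$ for every normalized $2$-cocycle $\Omega$.
\end{prop}

Fix a finite symmetric generating set $\Sigma$. Let $\cZ$ be the space of cocycles $g\mapsto D_gb+(g-1)\xi$ with $b,\xi\in\bR[\Gamma]$. All of them are rational. Write $1$ for the point mass at the identity.

\begin{lem}\label{lem:long}
There is a constant $C_1$ with the following property. For each $\varepsilon>0$ there are $D'\in\cZ$, $w\in\Gamma$, and $\zeta\in\bR[\Gamma]$ vanishing on $\Lambda$, such that
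\[
\max_{\sigma\in\Sigma}\|D'_\sigma\|_2<\varepsilon,\qquad\|D'_w-1-\zeta\|_2<\varepsilon,\qquad\|\zeta\|_2\leq C_1.
\]
\end{lem}

\begin{proof}
It suffices to find $D'$ in the pointwise $\ell^2$-closure of $\cZ$, with $\zeta\in\ell^2_\bR(\Gamma)$. Each $D_g$ lies in $L(\Gamma)$, so this closure contains the cocycles obtained from arbitrary real $b,\xi\in L(\Gamma)$. By nonamenability, $\sum_\sigma(\sigma-1)$ is invertible in $L(\Gamma)$. After adding a coboundary we may therefore assume that $\sum_\sigma D_\sigma=0$, with $D\neq0$ still taking values in $L(\Gamma)$.

Let $w_n$ be the simple random walk on $\Gamma$. Then $D_{w_n}$ is a martingale with increments bounded in operator norm, and $\bE\|D_{w_n}\|_2^2=n\nu$ for some $\nu>0$. Put $m_n=\bE\|D_{w_n}\|_4^4$. Expand the fourth power after one more step. The terms linear in the increment have mean zero, and H\"older's inequality gives $m_{n+1}\leq m_n+C(1+\sqrt{m_n})$. So $m_n\leq C'n^2$. Taking expectations shows that for every $n$ some $w\in\Gamma$ satisfies
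\[
\|D_w\|_2^2\geq\frac{n\nu}2+\frac{\nu}{2C'n}\|D_w\|_4^4.
\]
In particular $\|D_w\|_4^2\leq C_1\|D_w\|_2^2$, with $C_1$ independent of $n$.

Put $D''_g=D_gD_w^*/\|D_w\|_2^2$. Then $D''_w$ has coefficient $1$ at the identity, $\|D''_w\|_2\leq C_1$, and $\|D''_\sigma\|_2=O(n^{-1/2})$.

Before choosing $n$, fix $g_1,\dots,g_r$ in distinct right cosets of $\Lambda$. By malnormality, the sets $g_j^{-1}\Lambda g_j\setminus\{e\}$ are disjoint. For one of these elements, say $g$, the restriction of $D''_w$ to the corresponding set has norm at most $C_1/\sqrt r$. The cocycle $D'=D''g^{-1}$ satisfies
\[
D'_{gw}=D''_gg^{-1}+gD''_wg^{-1}.
\]
Let $\zeta$ be the restriction of the last term to $\Gamma\setminus\Lambda$. Choosing first $r$ and then $n$ large proves the lemma, with $gw$ in place of $w$.
\end{proof}

Let $c$ be a standard circular element free from $M$. Let $\cD$ be the $*$-algebra generated by $c$ and the $\lambda_g$. We write $\xi\cdot Z=\sum_h\xi(h)\lambda_hZ\lambda_h^*$.

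\begin{lem}\label{lem:flow}
Let $D'\in\cZ$, let $a$ be a self-adjoint finite linear combination of the $\lambda_g$, and put $Z=ac+c^*a$. There are a derivation $\delta\colon\cD\to M*W^*(c)$ and trace-preserving automorphisms $\beta_h$ of $M*W^*(c)$, for small $h>0$, such that
\[
\beta_h(x)=x+h\,\delta x+o(h)\quad\text{in }\|\cdot\|_2\text{ for }x\in\cD,
\]
and
\[
\delta\lambda_g=i\,(D'_g\cdot Z)\lambda_g,\qquad\|\delta c\|_2\leq C_a\max_\sigma\|D'_\sigma\|_2.
\]
The constant $C_a$ depends only on $a$.
\end{lem}

\begin{proof}
Assume first that $a=1$. Put $S=c+c^*$ and $S_g=\lambda_gS\lambda_g^*$. The $S_g$ form a free semicircular family. Write $D'_\sigma=b_\sigma+c_\sigma(1-T)^{-1}B$. We apply Proposition~\ref{prop:transport} to the constant path $P_t=M*W^*(S)$, with $a^t_\sigma=\lambda_\sigma$.

Hypothesis (a) holds for the semicircular element $Y=((1-T)^{-1}B)\cdot S$. Hypothesis (b) holds because the free Bernoulli shift acts on centered elements by a multiple of the regular representation.

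For (c) we must show that $\tau(\delta x)=0$. As in Proposition~\ref{prop:derivative}, it suffices to treat $x=S_{g_1}\cdots S_{g_k}$. With indices modulo $k$, the trace $\tau(\delta x)$ is $i$ times the sum over $j$ of the trace of $x$ with $(D'_{g_{j+1}}-D'_{g_j})\cdot S$ inserted after position $j$. Expand by the Wick formula. Fix the position $l$ paired with the inserted element, and fix the pairing of the other positions. The allowed places of insertion are the gaps on the boundary of the region of the disc that contains $l$. Consecutive such gaps are separated by $l$ itself, or by a chord that joins positions with the same index $g_j$. So the sum of the coefficients $(D'_{g_{j+1}}-D'_{g_j})(g_l)$ over these gaps telescopes to zero.

We obtain automorphisms $\beta_h$ of $M*W^*(S)$, which we extend by fixing $c-c^*$. This settles the case $a=1$, with $\delta c=0$.

Now conjugate by the automorphism that fixes $M$ and sends $c$ to $\omega\lambda_gc$, where $|\omega|=1$. This replaces $S$ by $\omega\lambda_gc+\bar\omega c^*\lambda_g^*$, and gives $\delta c=-\lambda_g^*(\delta\lambda_g)c$. The derivations that admit automorphisms $\beta_h$ as in the statement are closed under positive multiples, by rescaling $h$. They are closed under sums, by composing the automorphisms. Summing over the coefficients of $a$ proves the lemma.
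\end{proof}

\begin{lem}\label{lem:capture}
There is a constant $C_2$ with the following property. For each nonzero projection $p\in L_\Omega(\Lambda)$ and each $\varepsilon'>0$, there are a trace-preserving automorphism $\beta$ of $M*W^*(c)$ and a contraction $x\in M$ such that
\[
\max_\sigma\|\beta(\lambda_\sigma)-\lambda_\sigma\|_2<\varepsilon',\qquad\|\beta(x)-pc\|_2\leq C_2\tau(p).
\]
\end{lem}

\begin{proof}
Put $\alpha=\tau(p)$. Choose a trigonometric polynomial $a\in L_\Omega(\Lambda)$ with $0\leq a\leq1$ and $\|a-p\|_2\leq\alpha/3$. Then $\tau(a^2)\leq2\alpha$ and $\|a^2-a\|_2\leq\alpha$. Take $D',w,\zeta$ from Lemma~\ref{lem:long} for a small $\varepsilon$, and take $Z,\delta,\beta_h$ from Lemma~\ref{lem:flow}. Put $x_1=a\lambda_w$ and $x_2=ac\lambda_w$. Up to errors of $\|\cdot\|_2$-norm $O_a(\varepsilon)$,
\[
\delta x_1=i\,a(Z+\zeta\cdot Z)\lambda_w,\qquad\delta x_2=i\,ac(Z+\zeta\cdot Z)\lambda_w.
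\]

The maps $x\otimes y\mapsto xcy$ and $x\otimes y\mapsto xc^*y$ are isometries on $L^2(M)\otimes L^2(M)$ with orthogonal ranges. Also $\|a(cc^*-1)a\|_2=\tau(a^2)$. Hence
\begin{align*}
\|aZ-ac\|_2&=\|(a^2-a)c+ac^*a\|_2\leq3\alpha,\\
\|acZ-a\|_2&=\|acac+a(cc^*-1)a+a^2-a\|_2\leq7\alpha.
\end{align*}

Next, $a(\zeta\cdot Z)$ is the sum of
\[
\sum_h\zeta(h)\,a\lambda_ha\,c\,\lambda_h^*\qquad\text{and}\qquad\sum_h\zeta(h)\,a\lambda_h\,c^*a\lambda_h^*.
\]
In the first sum the terms are orthogonal, and $\|a\lambda_ha\|_2=\tau(a^2)$ for $h\notin\Lambda$ by malnormality. The terms of the second sum are also orthogonal. Indeed, for distinct $h,h'\notin\Lambda$, malnormality prevents $hh'^{-1}$ and $h^{-1}h'$ from both lying in $\Lambda$. So $\|a(\zeta\cdot Z)\|_2\leq4C_1\alpha$.

Finally, $E_M(ac(\zeta\cdot Z))=\zeta(e)a^2=0$. The Wick formula then gives
\[
\|ac(\zeta\cdot Z)\|_2=\|a\|_2\,\|\zeta\cdot Z\|_2=\sqrt2\,\tau(a^2)\|\zeta\|_2\leq3C_1\alpha.
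\]

Put $x_\pm=x_1\pm x_2$. For small $\varepsilon$ we have shown that $\|\delta x_\pm\mp ix_\pm\|_2\leq C\alpha$, where $C$ depends only on $C_1$. Thus
\[
\|\beta_h(x_\pm)-e^{\pm ih}x_\pm\|_2\leq hC\alpha+o(h).
\]
Let $\beta'=\beta_h^k$ with $h=\pi/(2k)$ and $k$ large. Since $\beta_h$ is an isometry for $\|\cdot\|_2$, we get $\|\beta'(x_\pm)\mp ix_\pm\|_2\leq2C\alpha$. Hence $\|\beta'(x_1)-ix_2\|_2\leq2C\alpha$. In the same way, $\|\beta'(\lambda_\sigma)-\lambda_\sigma\|_2=O_a(\varepsilon)$.

Let $\beta$ be the conjugate of $\beta'$ by the automorphism that fixes $M$ and sends $c$ to $c\lambda_w^*$. Then $\|\beta(-ix_1)-ac\|_2\leq2C\alpha$, and $\beta$ moves the $\lambda_\sigma$ by $O_a(\varepsilon)$. Take $x=-ix_1$ and $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
Let $N=M*W^*(c_1,c_2,\dots)$, where the $c_k$ are free standard circular elements. We use the following criterion \cite[Proposition~1.1]{Sh26b}. Suppose that every element of $N$ can be approximated in $\|\cdot\|_2$ by elements of $\beta(M)$, for trace-preserving automorphisms $\beta$ of $N$ that move any prescribed finite subset of $M$ as little as we wish. Then $M\cong N$.

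Fix $n$. We first approximate $c_1$ while fixing $c_2,\dots,c_n$. Choose a partition of unity $(p_j)_{j\in\bZ/r\bZ}$ in $L_\Omega(\Lambda)$ with $\tau(p_j)=1/r$. The matrix $(p_{j+k})_{j,k}$ is unitary. Put
\[
c_j'=p_jc_1+\sum_{k=1}^{r-1}p_{j+k}c_{n+k}.
\]
These elements have the same $M$-valued covariance as $c_1,c_{n+1},\dots,c_{n+r-1}$, and they generate the same algebra over $M$. So we may use them as free circular generators instead. Note that $c_1=\sum_jp_jc_j'$.

Apply Lemma~\ref{lem:capture} successively to the pairs $(p_j,c_j')$, obtaining $\beta^{(j)}$ and $x_j$. Extend each $\beta^{(j)}$ by fixing the other circular generators. Choose it so close to the identity on $M$ that it nearly fixes the prescribed finite set, all the projections $p_k$, and the earlier elements $x_k$. Then $\beta=\beta^{(0)}\cdots\beta^{(r-1)}$ satisfies $\|\beta(x_j)-p_jc_j'\|_2\leq2C_2/r$. Since the $p_j$ are orthogonal,
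\[
\Big\|\sum_jp_j\beta(x_j)-c_1\Big\|_2\leq\frac{2C_2}{\sqrt r}.
\]
As $\beta$ nearly fixes the $p_j$, the element $\beta(\sum_jp_jx_j)$ is within $3C_2/\sqrt r$ of $c_1$.

Repeat this for $c_2,\dots,c_n$ and compose, each time nearly fixing the elements of $M$ already chosen. We obtain $\beta$, as close to the identity on $M$ as we wish, for which $E_{\beta(M)}(c_k)$ is as close to $c_k$ as we wish for all $k\leq n$. These approximations have norm at most $2$. Hence any given $*$-polynomial in $c_1,\dots,c_n$ with coefficients in $M$ can be approximated from $\beta(M)$. Such polynomials are dense in $N$, so the criterion applies.
\end{proof}

\end{document}
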